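\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\trank}{\mathcal{T}_{\mathsf{rank}}}
\newcommand{\rank}{\mathsf{rank}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\pos}{pos}

\title{Weighted Matroid Intersection at the Unweighted Query Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Weighted matroid intersection asks for a heaviest set that is independent in
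  two given matroids.
  Let $n$ be the number of elements, let $r$ be the largest size of a common
  independent set, and suppose that the weights are integers of magnitude at
  most $W$.
  We give two deterministic exact algorithms.
  The first makes $\tO(n\sqrt{r}\log W)$ rank queries, improving the
  $\tO(nr^{3/4}\log W)$ bound of Tu [ISAAC'22].
  The second makes $\tO(nr^{3/4}\log W)$ independence queries.
  It improves the randomized $\tO(nr\log W)$ bound of Ene and Nguyen [2026] and
  shows that the weaker oracle also admits a subquadratic algorithm.
  Up to logarithmic factors, both bounds equal the best ones known without
  weights, where the second had been reached only with randomization.
  The main ingredients are shortest-path algorithms for weighted exchange
  graphs that use $\tO(n)$ rank queries or $\tO(n\sqrt{r})$ independence
  queries.
\end{abstract}

\section{Introduction}\label{sec:intro}

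\paragraph{Matroid Intersection.}
Matroids generalize linear independence of vectors and acyclicity of edge sets.
In \emph{matroid intersection}, the input is a pair of matroids on one ground
set $V$, and the task is to find as large a set as possible that both regard as
independent.
In the \emph{weighted} problem, the elements carry integer weights, and total
weight takes the place of size.
Special cases include the assignment problem and minimum-cost arborescences.
We write $n = |V|$, $r$ for the largest size of a common independent set, and
$W \geq 2$ for an upper bound on the absolute weights.

\paragraph{Oracle Model.}
A general matroid has no short description, so algorithms learn about it by
asking questions.
An \emph{independence query} asks whether a set is independent.
A \emph{rank query} asks how many of its elements can be kept in an independent
subset, and so reveals at least as much.
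We study the number of queries in both models.
Writing down the exchange graph used by the classical algorithms takes on the
order of $nr$ queries, and bounds below this are called \emph{subquadratic}.

\paragraph{Prior Work.}
Polynomial-time solvability goes back to Edmonds~\cite{edmonds1970}.
Without weights, Cunningham~\cite{cunningham1986} used $O(nr^{3/2})$
independence queries.
Chakrabarty, Lee, Sidford, Singla, and Wong~\cite{chakrabarty2019} and
Nguyen~\cite{nguyen2019} lowered this to $\tO(nr)$ by locating exchanges with
binary search,\footnote{The notation $\tO(\cdot)$ hides factors polynomial in
$\log n$.} and the former paper also gave an algorithm with $\tO(n\sqrt{r})$
rank queries.
Blikstad, van den Brand, Mukhopadhyay, and Nanongkai~\cite{blikstad2021} were
the first to go polynomially below $n^2$ independence queries.
Their main tool finds one augmenting path with $\tO(n\sqrt{r})$ queries using
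randomization, or with $\tO(nr^{2/3})$ queries deterministically.
With this tool, Blikstad~\cite{blikstad2021-2} obtained the current bounds of
$\tO(nr^{3/4})$ (randomized) and $\tO(nr^{5/6})$ (deterministic).

With weights, the classical algorithms~\cite{frank1981,brezovec1986} make
$O(nr^2)$ independence queries.
The scaling algorithms of Fujishige and Zhang~\cite{fujishige1995}, Shigeno and
Iwata~\cite{shigeno1995}, and Gabow and Xu~\cite{gabow1996} make
$\tO(nr^{3/2}\log W)$.
The cutting-plane method of Lee, Sidford, and Wong~\cite{lee2015} needs
$\tO(n^2\log W)$ independence queries or $\tO(nr\log W)$ rank queries.
The unweighted bounds carry over at the price of a factor
$W$~\cite{huang2016}.
Tu~\cite{tu2022} gave the first subquadratic algorithm with logarithmic
dependence on $W$, using $\tO(nr^{3/4}\log W)$ rank queries, and asked whether
independence queries also allow a subquadratic bound.
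The best result so far in that model is the recent randomized algorithm of Ene
and Nguyen~\cite{ene2026}, with $\tO(nr\log W)$ queries.
For $(1-\epsilon)$-approximation with fixed $\epsilon$, nearly linear bounds are
now known in both models~\cite{dudeja2026,huang2026,terao2026}.

\paragraph{Our Result.}
We close the polynomial gap between the weighted and the unweighted upper bounds
in both models.
Theorem~\ref{thm:formal} gives the logarithmic factors.

\begin{theorem}\label{thm:result}
  A maximum-weight common independent set can be found deterministically with
  $\tO(n\sqrt{r}\log W)$ rank queries, and also with $\tO(nr^{3/4}\log W)$
  independence queries.
\end{theorem}

Both algorithms run in polynomial time.
In the cost model of~\cite{tu2022}, where a rank query takes time $\trank$, the
first runs in $\tO(n\sqrt{r}\log W \cdot \trank)$ time.
The second is new even for unit weights, where it improves the deterministic
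bound from $\tO(nr^{5/6})$ to $\tO(nr^{3/4})$.
We also obtain bounds that do not depend on $W$, namely $\tO(nr)$ rank queries
and $\tO(nr^{3/2})$ independence queries (Corollary~\ref{cor:strong}).

Like~\cite{tu2022}, we work in the scaling framework
of~\cite{fujishige1995,shigeno1995}, in which an auction makes two bases nearly
equal and shortest augmenting paths finish the job.
Tu computes one such path with $\tO(n\sqrt{r})$ rank queries.
We reduce this to $\tO(n)$ by treating a step of Dijkstra's algorithm as a
dynamic bichromatic closest-pair problem.
This view is familiar from geometric matching~\cite{agarwal1999}, and our
solution follows the ideas of Eppstein~\cite{eppstein1995} and of Bentley and
Saxe~\cite{bentley1980}.

Independence queries can search an exchange graph from only one of its two
sides, and we need three ingredients to cope with this.
First, we run the auction in rounds, in the manner
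of~\cite{assadi2021,blikstad2025,huang2026,terao2026}.
Second, we add a middle phase in which an augmentation or a unit change of the
weights costs $\tO(n)$ queries.
It maintains a topological order of the zero-length edges, a device used for
circulations by Goldberg and Tarjan~\cite{goldberg1990} and for matroid
intersection by Gabow and Xu~\cite{gabow1996}.
Third, we compute a weighted shortest path deterministically with
$\tO(n\sqrt{r})$ independence queries.
The data structure behind this (Lemma~\ref{lem:in}) is our main technical
contribution.
The idea of learning a bounded number of neighbors of each vertex, and the
division into three phases, come from the unweighted algorithm
of~\cite{blikstad2021}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We abbreviate $S \cup \{y\}$ to $S + y$ and $S \setminus \{x\}$ to $S - x$.
For $S \subseteq V$, we put $\overline{S} = V \setminus S$ and
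$f(S) = \sum_{x \in S} f(x)$.
Operations on functions and inequalities between them are pointwise.
A directed edge $(u,v)$ has \emph{tail} $u$ and \emph{head} $v$.

\paragraph{Matroid.}
A \emph{matroid} $\M = (V,\I)$ has a nonempty family $\I$ of \emph{independent}
subsets of $V$.
The family is closed under taking subsets, and of two members of different
sizes, the smaller can be extended within $\I$ by an element of the larger.
\emph{Bases} are the maximal independent sets, and \emph{circuits} are the
minimal sets outside $\I$.
We write $\rank(S)$ for the largest size of an independent subset of $S$, and
$\spn(S) = \{y \mid \rank(S+y) = \rank(S)\}$.

A basis is \emph{$f$-maximum} if no basis has larger $f$-weight.
An \emph{exchange pair} of a basis $T$ is a pair $(x,y)$ with $x \in T$ and
$y \notin T$ such that $T - x + y$ is a basis.
We use three textbook facts (see~\cite[Chapters 39 and 40]{schrijver2003}).

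\begin{enumerate}[label=\textbf{F\arabic*.},ref=F\arabic*]
  \item\label{f:circuit} If $T$ is a basis and $y \notin T$, then $T + y$
    contains exactly one circuit $C$.
    For $x \in T$, the following are equivalent: $(x,y)$ is an exchange pair;
    $x \in C$; $y \notin \spn(T - x)$.
  \item\label{f:local} A basis is $f$-maximum if and only if $f(x) \geq f(y)$
    for all of its exchange pairs $(x,y)$.
    The greedy algorithm finds such a basis with $n$ independence queries.
  \item\label{f:dual} The complements of the bases of a matroid are the bases of
    a matroid, its \emph{dual}.
    For two matroids on disjoint sets, the unions of one basis from each are the
    bases of a matroid, their \emph{direct sum}.
\end{enumerate}

The input consists of $\M_1 = (V,\I_1)$, $\M_2 = (V,\I_2)$, and
$w \colon V \to \mathbb{Z}$.
We apply the usual reduction to common bases.
Delete the elements of negative weight and find a maximal common independent set
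$I$ greedily, with $O(n)$ queries.
Every common independent set has size at most $\rho = 2|I|$, so we are done if
$\rho = 0$.
Otherwise, add a set $Z$ of $\rho$ new elements of weight zero.
Declare $S$ independent in the $i$-th matroid when $|S| \leq \rho$ and
$S \setminus Z \in \I_i$.
The new rank function is
$\min\{\rho, \rank_i(S \setminus Z) + |S \cap Z|\}$, so a query of either kind
is answered by one original query of the same kind.
Any common independent set can be padded with elements of $Z$ to a common basis,
and $n$ and $r$ grow by at most constant factors.
From now on, therefore, $w \geq 0$, both matroids have rank $r$, the set $Z$ is
a common basis, and we seek a heaviest common basis.

\paragraph{Weight-Splitting.}
We use an integral form of the approximate weight-splittings
of~\cite{shigeno1995}.
A \emph{partial solution} for $c \colon V \to \mathbb{Z}$ is a tuple
$(w_1,w_2,S_1,S_2)$ such that $w_i \colon V \to \mathbb{Z}$, the set $S_i$ is a
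$w_i$-maximum basis of $\M_i$, and the \emph{slack}
\[
  \sigma = w_1 + w_2 - c
\]
satisfies $0 \leq \sigma \leq 2$.
Elements of $S_1 \setminus S_2$ are \emph{surplus} elements, and those of
$S_2 \setminus S_1$ are \emph{deficit} elements.
The \emph{gap} is $\Delta = |S_1 \setminus S_2| = |S_2 \setminus S_1|$.
A \emph{solution} is a partial solution with gap zero.

\paragraph{Matroid Algorithms.}
Exchange pairs are found by binary search.

\begin{lemma}[\cite{chakrabarty2019,nguyen2019}]\label{lem:search}
  Let $S$ be a basis of $\M_i$.
  \begin{enumerate}[label=(\alph*)]
    \item Given $y \notin S$ and a list of elements of $S$, we can find the
      first $x$ on the list for which $(x,y)$ is an exchange pair, or learn that
      there is none, with $O(\log n)$ independence queries.
    \item Given $x \in S$ and a list of elements of $\overline{S}$, we can find
      the first $y$ on the list for which $(x,y)$ is an exchange pair, or learn
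      that there is none, with $O(\log n)$ rank queries.
  \end{enumerate}
\end{lemma}

Indeed, by~\ref{f:circuit}, a prefix $Q$ of the list contains a suitable element
exactly when $(S \setminus Q) + y$ is independent in case (a), and exactly when
$(S - x) \cup Q$ has rank $r$ in case (b).

An exchange pair $(b,a)$ of an $f$-maximum basis $T$ is \emph{tight} if
$f(b) = f(a)$.
To \emph{pivot} on a tight pair $(b,a)$ is to replace $T$ by $T - b + a$, which
is again $f$-maximum.
The following form of a standard exchange argument limits the effect of a pivot.

\begin{lemma}[See Appendix~\ref{app:proofs}]\label{lem:pivot}
  Let $(b,a)$ be a tight pair of an $f$-maximum basis $T$ of a matroid.
  If $(x,y)$ is a tight pair of exactly one of $T$ and $T - b + a$, then
  \begin{enumerate}[label=(\roman*)]
    \item $x = a$, or $(x,a)$ is a tight pair of $T$; and
    \item $y = b$, or $(b,y)$ is a tight pair of $T$.
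  \end{enumerate}
\end{lemma}

\subsection{The Framework}

The weights are revealed one bit at a time, and the next theorem handles one
bit.

\begin{theorem}\label{thm:scale}
  Let $c, c' \colon V \to \mathbb{Z}$ satisfy $0 \leq c - 2c' \leq 1$.
  From a solution for $c'$, we can compute a solution for $c$ with
  $O(n\sqrt{r}\log^{3/2} n)$ rank queries, or with $O(nr^{3/4}\log^{3/2} n)$
  independence queries.
\end{theorem}

\begin{theorem}[Weighted Matroid Intersection]\label{thm:formal}
  There are deterministic algorithms that find a maximum-weight member of
  $\I_1 \cap \I_2$ with $O(n\sqrt{r}\log^{3/2} n \log(rW))$ rank queries and
  with $O(nr^{3/4}\log^{3/2} n \log(rW))$ independence queries, respectively.
\end{theorem}

\begin{proof}
  Put $c_j = \lfloor (2r+1)w/2^j \rfloor$, and let $J$ be the least integer with
  $2^J > (2r+1)W$.
  Then $(0,0,Z,Z)$ is a solution for $c_J = 0$.
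  Applying Theorem~\ref{thm:scale} $J$ times gives a solution
  $(w_1,w_2,S^*,S^*)$ for $c_0 = (2r+1)w$.
  Any common basis $S$ satisfies
  \[
    c_0(S) \leq w_1(S) + w_2(S) \leq w_1(S^*) + w_2(S^*) \leq c_0(S^*) + 2r.
  \]
  Dividing by $2r+1$ and using integrality gives $w(S) \leq w(S^*)$.
\end{proof}

It remains to establish Theorem~\ref{thm:scale}.

\section{The Algorithm}

Let $(w_1',w_2',S',S')$ be the given solution for $c'$.
We start from the weights $w_1^0 = 2w_1'$ and $w_2^0 = c - 2w_1'$ and from greedy
bases for them.
This is a partial solution for $c$ with slack zero.
We measure later weights against the initial ones by
\[
  p_1 = w_1^0 - w_1 \qquad\text{and}\qquad p_2 = w_2 - w_2^0,
\]
so that $\sigma = p_2 - p_1$.
A partial solution is \emph{anchored} if $p_1 \geq 0$ and $p_1$ vanishes on the
deficit elements.
All of our bounds on the gap come from the next lemma, which adapts an estimate
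of Shigeno and Iwata.

\begin{lemma}[Cf.~\cite{shigeno1995}; see Appendix~\ref{app:proofs}]
  \label{lem:gap}
  An anchored partial solution satisfies $p_1(S_1 \setminus S_2) \leq 7r$.
\end{lemma}

\subsection{Weight Adjustment}\label{sec:adjustment}

The first phase is an auction.
Its rank-query version is that of~\cite{shigeno1995,tu2022}, and we describe it
first because the other version builds on it.

\begin{lemma}\label{lem:adjust}
  For any integer $k \geq 1$, we can compute an anchored partial solution with
  $\sigma \leq 1$ and $\Delta \leq 8r/k$ using $O(nk\log n)$ rank queries, or
  using $O(nk^2\log n)$ independence queries.
\end{lemma}

\begin{proof}
  Call a surplus element $x$ of slack $1$ \emph{active} if $p_1(x) < k$ and
  \emph{frozen} if $p_1(x) = k$.
  There are two operations.
  \begin{itemize}
    \item To \emph{raise} a surplus element $x$ of slack $0$, pivot on a tight
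      pair $(z,x)$ of $S_2$ if there is one. Then add $1$ to $w_2(x)$.
    \item To \emph{lower} an active element $x$, pivot on a tight pair $(x,y)$
      of $S_1$ if there is one. Then subtract $1$ from $w_1(x)$.
  \end{itemize}
  Both keep $S_i$ a $w_i$-maximum basis.
  If there is a pivot, then the change of weight favors the new basis.
  If there is none, then every inequality of~\ref{f:local} that involves $x$ is
  strict and survives a change by $1$.

  An element enters $S_2$ only while in $S_1$, and leaves $S_1$ only while
  outside $S_2$.
  Hence the set of deficit elements can only shrink.
  Since $w_1$ changes only outside $S_2$, the partial solution stays anchored.
  We always have $0 \leq \sigma \leq 1$, $p_1 \leq k$, and $p_2 \leq k+1$, so
  each element is raised at most $k+1$ times and lowered at most $k$ times.

  \medskip\noindent\emph{Rank queries.}
  Apply the operations for as long as possible.
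  Each takes one call to Lemma~\ref{lem:search}, on $S_2$ sorted by increasing
  $w_2$ or on $\overline{S_1}$ sorted by decreasing $w_1$.
  The pair returned is tight if any pair is.
  In the end all surplus elements are frozen, and Lemma~\ref{lem:gap} gives
  $\Delta \leq 7r/k$.

  \medskip\noindent\emph{Independence queries.}
  Raising uses only Lemma~\ref{lem:search}(a).
  Lowering is done in batches, by repeating the following round.
  \begin{enumerate}
    \item Raise surplus elements of slack $0$ until none is left.
      Let $X$ be the set of active elements.
      If $|X| \leq r/k$, then stop.
    \item Examine once each $y$ that is outside $S_1$ when this step begins.
      Use Lemma~\ref{lem:search}(a) to look for a tight pair $(x,y)$ of the
      current $S_1$ with $x \in X$.
      If one is found, then pivot on it, raise $y$ if it is now a surplus
      element of slack $0$, and finally add $y$ to $X$ if it is active.
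      The element $x$ stays in $X$.
    \item Subtract $1$ from $w_1(x)$ for every $x \in X$.
  \end{enumerate}
  Until Step~3, the members of $X$ have slack $1$, have $p_1 < k$, and lie
  outside $S_2$.
  So the invariants above persist, provided that $S_1$ is still $w_1$-maximum
  after Step~3.
  By~\ref{f:local} and integrality, it suffices to show that when Step~2 ends,
  $S_1$ has no tight pair $(x,y)$ with $x \in X$ and $y \notin X$.

  Fix $y \notin S_1 \cup X$ at that moment.
  Only members of $X$ leave $S_1$ in Step~2, so $y$ was outside $S_1$ throughout
  the step.
  Thus $y$ was examined, and at that time there was no tight pair $(x,y)$ with
  $x \in X$.
  Suppose that this still holds just before a later pivot of $S_1$ on $(b,a)$.
  Since $b \in X$, we have $y \neq b$, and $(b,y)$ is not a tight pair.
  By Lemma~\ref{lem:pivot}(ii), the pivot leaves the tight pairs ending in $y$
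  unchanged.
  In particular $(a,y)$ is not one of them, so the property holds afterwards
  even if $a$ joins $X$.

  To count the rounds, consider
  \[
    \Phi = w_2(S_2) - w_1(S_1) - \Delta + (\text{number of frozen elements}).
  \]
  Frozen elements stay frozen, so none of the four signed terms ever decreases.
  A pivot on $(x,y)$ in Step~2 leaves $|X \cap S_1|$ unchanged if $y$ joins $X$,
  and otherwise reduces it by one.
  In the latter case, either $y$ was a deficit element and $\Delta$ drops, or
  raising $y$ puts it into $S_2$ and $w_2(S_2)$ grows, or $y$ becomes frozen.
  Each of these increases $\Phi$.
  Step~3 increases $\Phi$ by the final value of $|X \cap S_1|$.
  A complete round therefore increases $\Phi$ by at least the initial size of
  $X$, which exceeds $r/k$.

  Since $w_1 \geq w_1^0 - k$ and $w_2 \leq w_2^0 + k + 1$, and both bases are
  always maximum, $\Phi$ grows by at most $(2k+3)r$ in total.
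  So there are $O(k^2)$ rounds.
  Each makes at most $n$ calls to Lemma~\ref{lem:search}(a) apart from the
  raises, of which there are $O(nk)$ overall.
  At the end, every surplus element is active or frozen.
  At most $r/k$ are active, and at most $7r/k$ are frozen by
  Lemma~\ref{lem:gap}.
\end{proof}

\subsection{Augmentation}\label{sec:augmentation}

The remaining gap is closed along paths in the following graph.
As in the independent assignment setting of~\cite{fujishige1995}, it has one
copy of the ground set for each matroid.

\paragraph{Exchange Graph.}
Give each $x \in V$ two copies $x^1$ and $x^2$, called \emph{twins}.
Write $S^i = \{x^i \mid x \in S\}$ and $U = V^1 \cup V^2$.
Let $\mathcal{N}$ be the direct sum of $\M_1$ on $V^1$ and the dual of $\M_2$ on
$V^2$ (see~\ref{f:dual}).
We encode $(w_1,w_2,S_1,S_2)$ by
\[
  T = (S_1)^1 \cup (\overline{S_2})^2, \qquad
  \phi(x^1) = w_1(x), \qquad \phi(x^2) = -w_2(x).
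\]
Then $T$ is a $\phi$-maximum basis of $\mathcal{N}$ if and only if $S_i$ is a
$w_i$-maximum basis of $\M_i$ for both $i$.
The \emph{exchange graph} $G$ has vertex set $U$.
Its \emph{exchange edges} are the exchange pairs of $T$, that is, the members of
\begin{align*}
  E_1 &= \{(x^1,y^1) \mid (x,y) \text{ is an exchange pair of $S_1$ in $\M_1$}\},\\
  E_2 &= \{(y^2,x^2) \mid (x,y) \text{ is an exchange pair of $S_2$ in $\M_2$}\}.
\end{align*}
An exchange edge $(u,v)$ has length $\ell(u,v) = \phi(u) - \phi(v)$.
For every $x \in V$ there are also two \emph{twin edges}, with
$\ell(x^1,x^2) = \sigma(x)$ and $\ell(x^2,x^1) = 2 - \sigma(x)$.

Since $\sigma(x) = \phi(x^1) - \phi(x^2) - c(x)$, the length of every edge
$(u,v)$ is $\phi(u) - \phi(v)$ plus a term that does not depend on $\phi$.
By~\ref{f:local}, a basis $T$ and an integral $\phi$ encode a partial solution
exactly when all lengths are nonnegative.
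Edges of length zero are \emph{tight}, so the tight exchange edges are the tight
pairs of $T$.

Both copies of a surplus element lie in $T$, and we call them \emph{sources}.
Both copies of a deficit element lie outside $T$, and we call them \emph{sinks}.
Every other element has exactly one copy in $T$.

\begin{lemma}[Cf.~\cite{fujishige1995}; see Appendix~\ref{app:proofs}]
  \label{lem:path}
  If $\Delta > 0$, then $G$ has a path from a source to a sink.
\end{lemma}

An \emph{augmenting path} is a simple path from a source to a sink that contains
no other source or sink.
It starts with an exchange edge, and the only edge leaving a vertex outside $T$
goes to its twin.
So it has the form
\begin{equation}\label{eq:path}
  b_1, a_1, b_2, a_2, \ldots, b_m, a_m,
\end{equation}
where each $(b_j,a_j)$ is an exchange edge and $b_{j+1}$ is the twin of $a_j$.
Suppose that we manage to pivot on all of the pairs $(b_j,a_j)$, in some order.
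Then every element with a copy on the path has exactly one copy in the new basis.
Hence one surplus element and one deficit element disappear, and no new ones
arise.

We have two ways of doing this.
The first is cheap while the gap is large, and the second works for any gap.

\begin{lemma}\label{lem:sweep}
  Given an anchored partial solution with $\sigma \leq 1$ and gap $\Delta$, and
  an integer $K \geq 1$, we can compute an anchored partial solution with gap at
  most $7r/K$ using $O((\Delta + K)n\log n)$ independence queries.
\end{lemma}

\begin{lemma}\label{lem:dijkstra}
  Given a partial solution with gap $\Delta > 0$, we can compute one with gap
  $\Delta - 1$ using $O(n\log^2 n)$ rank queries, or using
  $O(n\sqrt{r}\log^2 n)$ independence queries.
\end{lemma}

Together with the auction, these lemmas give Theorem~\ref{thm:scale}.

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
  With rank queries, use Lemma~\ref{lem:adjust} with
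  $k = \lceil\sqrt{r\log n}\,\rceil$, and then use Lemma~\ref{lem:dijkstra} at
  most $8r/k$ times.
  The number of queries is
  \[
    O\bigl(nk\log n + (r/k)\,n\log^2 n\bigr) = O(n\sqrt{r}\log^{3/2} n).
  \]

  With independence queries, use Lemma~\ref{lem:adjust} with
  $k = \lceil r^{1/3} \rceil$, which leaves a gap of at most $8r^{2/3}$.
  Next use Lemma~\ref{lem:sweep} with $K = \lceil r^{3/4}\sqrt{\log n}\,\rceil$,
  and then use Lemma~\ref{lem:dijkstra} at most $7r/K$ times.
  The number of queries is
  \[
    O\bigl(nr^{2/3}\log n + nK\log n + (r/K)\,n\sqrt{r}\log^2 n\bigr)
      = O(nr^{3/4}\log^{3/2} n). \qedhere
  \]
\end{proof}

\begin{corollary}\label{cor:strong}
  Whatever the value of $W$, weighted matroid intersection can be solved
  deterministically with $O(nr\log^2 n)$ rank queries, or with
  $O(nr^{3/2}\log^2 n)$ independence queries.
\end{corollary}

\begin{proof}
  Take $c = (2r+1)w$, $w_1 = c$, $w_2 = 0$, and greedy bases.
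  At most $r$ applications of Lemma~\ref{lem:dijkstra} give a solution for $c$.
  It is optimal by the calculation in the proof of Theorem~\ref{thm:formal}.
\end{proof}

We turn to Lemma~\ref{lem:sweep}.
With independence queries, an edge of $E_1$ can be found efficiently only from
its head.
A graph search must therefore ask each head whether it has been reached, and may
have to ask many times.
If a topological order is known, then asking once is enough.
We allow slack $2$, although the auction never creates it, precisely so that
such an order exists at the start.

\begin{proof}[Proof of Lemma~\ref{lem:sweep}]
  We maintain a linear order $\prec$ on $U$ that is \emph{valid}, meaning that
  $u \prec v$ for every tight edge $(u,v)$.
  Initially $\sigma \leq 1$, so no tight edge goes from $V^2$ to $V^1$.
  Listing $V^1 \cap T$, $V^1 \setminus T$, $V^2 \cap T$, and $V^2 \setminus T$
  one after another thus gives a valid order.

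  Each iteration first computes the set $F$ of vertices reachable from the
  sources along tight edges.
  Start with the sources in $F$, and process the vertices $v$ in order as
  follows.
  \begin{itemize}
    \item If $v \in V^1 \setminus T$ and a tight edge of $E_1$ enters $v$ from
      $F$, then add $v$ to $F$.
    \item If $v$ is now in $F$, then add to $F$ the heads of all tight twin
      edges and tight edges of $E_2$ that leave $v$.
  \end{itemize}
  As the order is valid, induction shows that a processed vertex is in $F$ if
  and only if it is reachable.
  The first item takes one call to Lemma~\ref{lem:search}(a), on the vertices of
  $F \cap V^1 \cap T$ with the same $\phi$-value as $v$.
  For $v \in V^2 \cap T$, the second item repeatedly calls
  Lemma~\ref{lem:search}(a) on the vertices of $V^2 \setminus (T \cup F)$ with
  the same $\phi$-value as $v$.
  Every call either enlarges $F$ or is the last one for $v$, so $O(n\log n)$
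  queries suffice.
  The iteration continues in one of two ways.

  \medskip\noindent\emph{Case 1: $F$ contains no sink.}
  Subtract $1$ from $\phi$ on $F$.
  Move $F$ to the front of the order, keeping the relative orders within $F$ and
  within $U \setminus F$.
  Edges leaving $F$ had length at least $1$, so their lengths remain
  nonnegative, and they now point forward.
  Edges entering $F$ now have positive length, and the other edges are
  unaffected.
  Thus we have a partial solution and a valid order.
  The value of $p_1$ grows by $1$ on all surplus elements and does not change on
  deficit elements, so the partial solution is still anchored.

  \medskip\noindent\emph{Case 2: $F$ contains a sink.}
  Move $F$ to the back of the order, again keeping the relative orders.
  The order stays valid because no tight edge leaves $F$.
  Define the \emph{parent} of a vertex $v$ as the last $u$ in the order for
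  which $(u,v)$ is a tight edge.
  A vertex of $F$ that is not a source is entered by a tight edge from $F$.
  Since $F$ is a final segment, its parent is in $F$.

  Start at the first sink in $F$ and follow parents until a source is met.
  This is one backward scan of the order with at most one query per vertex.
  It gives an augmenting path~\eqref{eq:path} in which
  $b_1 \prec a_1 \prec \cdots \prec b_m \prec a_m$ and each $b_j$ is the parent
  of $a_j$.
  For $j = m, m-1, \ldots, 1$, pivot on $(b_j,a_j)$ and move $a_j$ to the
  position immediately before $b_j$.

  We show by induction that before step $j$ the order is valid and $b_i$ is the
  parent of $a_i$ for every $i \leq j$.
  In particular, the pivot is legal.
  Write $(b,a) = (b_j,a_j)$.
  The edge $(b,a)$ disappears with the pivot.
  All other old tight edges into $a$ have tails before $b$, so every surviving
  tight edge still points forward.
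  Let $(u,v)$ be a new tight edge.
  It is an exchange pair of $T - b + a$, so $u \neq b$ and $v \neq a$.
  By Lemma~\ref{lem:pivot}, either $u = a$ or $(u,a)$ was tight, and either
  $v = b$ or $(b,v)$ was tight.
  In the new order we therefore have $u \preceq a \prec b \preceq v$.
  So the order is valid after step $j$.

  For $i < j$ we had $a_i \prec b$, so $(b,a_i)$ was not a tight edge.
  By Lemma~\ref{lem:pivot}(ii), the tight edges into $a_i$ are unchanged.
  The part of the order before $a_i$ is unchanged too, and hence so is the
  parent of $a_i$.
  This completes the induction.
  The gap drops by one, and the partial solution remains anchored.

  \medskip
  We stop when the gap is zero or Case~1 has occurred $K$ times, which takes at
  most $\Delta + K$ iterations.
  A surplus element that remains was one throughout, so it has $p_1 \geq K$.
  By Lemma~\ref{lem:gap}, there are at most $7r/K$ such elements.
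\end{proof}

For Lemma~\ref{lem:dijkstra} we run Dijkstra's algorithm.
The only part that needs queries is choosing the next edge, and we isolate it as
a separate problem.

\paragraph{The Cheapest-Edge Problem.}
A fixed but unknown bipartite graph has its edges directed from a set $A$ of
\emph{tails} to a set $H$ of \emph{heads}, where $|A| + |H| = n$.
Each head $v$ has a known value $\beta(v)$.
At first, no tail is \emph{open} and every head is \emph{alive}.
Then up to $n$ \emph{events} arrive one at a time.
An event either opens a new tail $u$ and reveals a value $\alpha(u)$, or deletes
an alive head.
An edge $(u,v)$ is \emph{available} if $u$ is open and $v$ is alive, and its
\emph{cost} is $\alpha(u) + \beta(v)$.
After every event we must report a cheapest available edge, or that there is
none.

The graph is accessed through \emph{searches}.
An \emph{out-search} takes a tail and a list of heads, and an \emph{in-search}
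takes a head and a list of tails.
Each returns the first neighbor on the list, if any.
Tails need not be open to take part in a search.
The next three lemmas are proved in Section~\ref{sec:cheapest}.

\begin{lemma}\label{lem:both}
  The cheapest-edge problem can be solved with $O(n\log n)$ searches.
\end{lemma}

\begin{lemma}\label{lem:out}
  If $|H| = r$, then it can be solved with $O(n\sqrt{r})$ out-searches and no
  in-searches.
\end{lemma}

\begin{lemma}\label{lem:in}
  If $|A| = r$, then it can be solved with $O(n\sqrt{r}\log n)$ in-searches and
  no out-searches.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:dijkstra}]
  Run Dijkstra's algorithm from the set of sources with the lengths
  $\ell^+ = 2n\ell + 1$, and stop when the first sink $v^*$ is visited.
  This happens by Lemma~\ref{lem:path}.
  Let $d$ and $d^+$ denote the distances from the sources under $\ell$ and
  $\ell^+$.
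  A simple path has fewer than $2n$ edges, so $d = \lfloor d^+/(2n) \rfloor$.

  Once the sources are visited, each step needs an edge $(u,v)$ from a visited
  to an unvisited vertex that minimizes $d^+(u) + \ell^+(u,v)$.
  The twin edges are known.
  For each $E_i$ we use one instance of the cheapest-edge problem, with
  $A = V^i \cap T$, $H = V^i \setminus T$, and
  \[
    \alpha(u) = d^+(u) + 2n\phi(u) + 1, \qquad \beta(v) = -2n\phi(v).
  \]
  Visiting a tail opens it, and visiting a head deletes it.

  By Lemma~\ref{lem:search}, any search takes $O(\log n)$ rank queries, so
  Lemma~\ref{lem:both} gives a total of $O(n\log^2 n)$.
  For $E_1$ we have $|A| = r$, and an in-search is a call to
  Lemma~\ref{lem:search}(a).
  For $E_2$ we have $|H| = r$, and an out-search is such a call.
  So Lemmas~\ref{lem:in} and~\ref{lem:out} give a total of
  $O(n\sqrt{r}\log^2 n)$ independence queries.

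  The rest needs no queries.
  As $\ell^+ > 0$, the shortest path $P$ found to $v^*$ is an augmenting path.
  Put $D = d(v^*)$ and update
  \begin{equation}\label{eq:update}
    \phi(v) \gets \phi(v) - D + \min\{d(v), D\} \qquad (v \in U).
  \end{equation}
  Unvisited vertices have $d(v) \geq D$, so only visited ones are affected.
  The length of an edge $(u,v)$ becomes
  $\ell(u,v) + \min\{d(u),D\} - \min\{d(v),D\}$.
  This is nonnegative because $d(v) \leq d(u) + \ell(u,v)$ and $\ell \geq 0$,
  and it is zero on $P$.
  Moreover, no tight edge leads from a vertex of $P$ to a later vertex of $P$
  other than its successor.
  Such an edge would give a path to $v^*$ with the same old $\ell$-length as $P$
  and fewer edges, contradicting the choice of $P$.

  Write $P$ as in~\eqref{eq:path}, and pivot on $(b_j,a_j)$ for
  $j = 1, \ldots, m$.
  Suppose that before step $j$, the tight edges entering $a_j$ and the later
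  vertices of $P$ are as they were just after~\eqref{eq:update}.
  Then $(b_j,a_j)$ is tight, and no tight edge goes from $b_j$ to a vertex of
  $P$ after $a_j$.
  By Lemma~\ref{lem:pivot}(ii), the pivot does not change the tight edges
  entering those vertices.
  By induction all $m$ pivots are legal, and the gap drops by one.
\end{proof}

\subsection{Finding Cheapest Edges}\label{sec:cheapest}

Sort the heads by increasing $\beta$, breaking ties once and for all, and write
$v' < v$ when $v'$ comes first.
Keep the open tails sorted by increasing $\alpha$.
Then one search finds a cheapest available edge at any given open tail or alive
head.

When both kinds of search are allowed, we group the open tails as in a binary
counter.
A group formed from $m$ events is needed for fewer than $m$ further events, so it
is enough to know the $m$ heads closest to it.

\begin{proof}[Proof of Lemma~\ref{lem:both}]
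  An alive head may store one available edge into it, its \emph{label}.
  To \emph{refresh} a head is to set its label to a cheapest available edge into
  it, using one in-search.
  Tails never close, so the cost of a label never increases.
  After processing each event, we report a cheapest label of an alive head.

  Let $m(t)$ be the largest power of two dividing $t$, and let $A_t$ be the set
  of tails opened by the events with numbers in $(t - m(t), t]$.
  Event $t$ is processed as follows, starting with an empty heap and with no
  head marked.
  A \emph{move} of $u \in A_t$ finds the first unmarked alive neighbor $v$ of
  $u$ by an out-search.
  If $v$ exists, then it is marked and refreshed, and $(u,v)$ is put into the
  heap.
  First, every $u \in A_t$ makes one move.
  Then, $m(t)$ times or until the heap is empty, we extract a cheapest edge from
  the heap and let its tail move again.
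  This takes at most $4m(t)$ searches, and $\sum_{t \leq n} m(t) = O(n\log n)$.

  Let $(u,v)$ be an available edge after event $s$, and let $\gamma$ be its
  cost.
  We must show that some alive head has a label of cost at most $\gamma$.
  Let $t$ range over the positive integers obtained from $s$ by setting some
  number, possibly zero, of its lowest binary digits to $0$.
  The intervals $(t - m(t), t]$ partition $(0,s]$, and each such $t$ satisfies
  $0 \leq s - t < m(t)$.
  Choose the one with $u \in A_t$.

  If $v$ was marked at event $t$, then its own label has cost at most $\gamma$.
  Otherwise, $v$ was a candidate in every move of $u$ at that event.
  So before each attempted extraction, the heap held an edge of $u$ with cost at
  most $\gamma$.
  Hence $m(t)$ edges were extracted, all of cost at most $\gamma$.
  Their heads are distinct and were refreshed.
  Fewer than $m(t)$ events have occurred since, so one of these heads is still
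  alive.
\end{proof}

With out-searches alone, we use the buffering idea of~\cite{tu2022}, but empty
the buffer by searching from its own side.

\begin{proof}[Proof of Lemma~\ref{lem:out}]
  Let $q = \lceil\sqrt{r}\,\rceil$.
  Newly opened tails enter a buffer, which is emptied whenever it holds $q$
  tails.
  To empty it, take its tails by increasing $\alpha$.
  For each, use repeated out-searches to find all alive neighbors not yet found
  during this emptying, and store the edges found.
  This takes at most $q + r$ searches, and it stores a cheapest edge from the
  buffer to each alive head that has one.

  After every event, each tail in the buffer finds its first alive neighbor.
  A cheapest available edge occurs among these edges and the stored ones.
  The number of searches is at most $nq + (n/q)(q+r) = O(n\sqrt{r})$.
\end{proof}

The case of in-searches alone is the hardest, since we cannot ask all heads after
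every event.
Suppose, however, that for every unknown edge $(u,v)$ into a head $v$, we already
know $h$ alive neighbors of $u$ that precede $v$.
Then the unknown edges into $v$ cannot matter until $h$ more heads have been
deleted, and we may ignore $v$ for that long.
We therefore give each head a \emph{period} at which it is inspected, and halve
the period whenever about $\sqrt{r}$ more edges into the head have been learned.
We will show that only $O(h\sqrt{r})$ heads have period $h$ at any moment.
Each value of $h$ then accounts for $O(n\sqrt{r})$ inspections.

\begin{proof}[Proof of Lemma~\ref{lem:in}]
  Let $q = \lceil\sqrt{r}\,\rceil$, and let $2^L$ be the least power of two
  larger than $n$.
  In this proof, the \emph{time} $t$ is the number of deletions so far.
  We keep a set $R$ of \emph{recorded} edges, whose tails may or may not be
  open.
  An edge leaves $R$ exactly when its head is deleted.
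  For a tail $u$ and an alive head $v$, let
  \[
    \pos(u,v) = |\{v' < v \mid (u,v') \in R\}|.
  \]
  Each alive head $v$ has a period
  $\pi(v) \in \{2^L, 2^{L-1}, \ldots, 1, \frac12\}$, initially $2^L$.
  A head with period $\frac12$ is \emph{hot}.

  At time $0$ and after each deletion, we take the alive heads that are not hot
  and whose period divides $t$, and inspect them \emph{in increasing order}.
  To \emph{inspect} $v$, repeat the following steps.
  \begin{enumerate}
    \item Make an in-search from $v$ among the tails $u$ with $(u,v) \notin R$
      and $\pos(u,v) < \pi(v)$.
      If it fails, then end the inspection.
    \item Add the edge found to $R$, and call the current value of $\pi(v)$ its
      \emph{class}.
    \item If $q$ recorded edges into $v$ now have this class, then halve
      $\pi(v)$.
      If $v$ has become hot, then end the inspection.
  \end{enumerate}

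  \begin{claim}\label{claim:safe}
    Let $v$ be alive and not hot at time $t$, and suppose that its inspection at
    time $t$, if it has one, is over.
    Then every edge $(u,v) \notin R$ satisfies
    \[
      \pos(u,v) \geq \pi(v) - (t \bmod \pi(v)) > 0.
    \]
  \end{claim}

  \begin{proof}
    Let $t_0$ be the time of the latest inspection of $v$.
    It exists because all heads are inspected at time $0$.
    The period has not changed since that inspection ended.
    It divides $t_0$ and no integer in $(t_0,t]$, so
    $t - t_0 = t \bmod \pi(v)$.
    The inspection ended with a failed search, and at that moment
    $\pos(u,v) \geq \pi(v)$.
    Each deletion since then has decreased $\pos(u,v)$ by at most one, and
    recording an edge never decreases it.
  \end{proof}

  \begin{claim}\label{claim:few}
    For every tail $u$ and every $h \in \{1,2,4,\ldots,2^L\}$, the set $R$ never
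    contains more than $h$ edges of class $h$ leaving $u$.
  \end{claim}

  \begin{proof}
    Consider the moment, at some time $t$, when an edge $(u,v)$ is recorded with
    class $h$.
    Then $h$ divides $t$, and $\pos(u,v) < h$.
    Let $(u,v') \notin R$ be an edge whose head $v' < v$ is alive, and suppose
    that $\pi(v') \geq h$.
    Claim~\ref{claim:safe} applies to $v'$, because inspections are made in
    increasing order.
    Both $\pi(v')$ and $t$ are multiples of $h$, so the lower bound in that
    claim is a positive multiple of $h$.
    This gives $\pos(u,v) \geq \pos(u,v') \geq h$, a contradiction.
    Hence $\pi(v') < h$.
    Periods never increase, so $(u,v')$ will never be recorded with class $h$.

    It follows that the edges of class $h$ leaving $u$ are recorded in
    increasing order of their heads.
    When $(u,v)$ is recorded, all earlier ones that are still in $R$ are
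    therefore counted by $\pos(u,v)$, which is at most $h - 1$.
  \end{proof}

  For $h \in \{1,2,4,\ldots,2^L\}$, an alive head with period below $h$ is
  entered by $q$ edges of class $h$ in $R$.
  By Claim~\ref{claim:few}, $R$ has at most $rh$ edges of that class.
  At every moment, then,
  \begin{equation}\label{eq:count}
    |\{v \text{ alive} \mid \pi(v) < h\}| \leq rh/q.
  \end{equation}
  In particular, at most $r/q$ alive heads are hot.

  After an event and the inspections that it triggers, we make one in-search
  from each alive hot head to find a cheapest available edge into it.
  We report a cheapest edge among these and the available edges of $R$.
  To see that this is correct, take a cheapest available edge $(u,v)$.
  We may assume that $v$ is the first alive neighbor of $u$, and then
  $\pos(u,v) = 0$.
  By Claim~\ref{claim:safe}, either $v$ is hot or $(u,v) \in R$.
  In both cases the reported edge costs no more than $(u,v)$.

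  It remains to count the searches.
  Reporting takes at most $nr/q$ of them.
  A successful search in an inspection records an edge, which happens at most
  $q(L+1)$ times per head.
  Each inspection has at most one failed search, and there are at most $n$
  inspections at time $0$.
  A later inspection starts with some period $h < 2^L$, at one of at most $n/h$
  times.
  By~\eqref{eq:count} applied to $2h$, at most $2rh/q$ alive heads have period
  $h$ at the start of any such time.
  The total is at most
  \[
    \frac{nr}{q} + nq(L+1) + n
      + \sum_{j=0}^{L-1} \frac{n}{2^j}\cdot\frac{2r \cdot 2^j}{q}
    = O(n\sqrt{r}\log n). \qedhere
  \]
\end{proof}

\subsection{Bounding the Numbers and the Running Time}\label{sec:bounding}

We check that the algorithms of Theorem~\ref{thm:formal} use only integers of
$O(\log(nW))$ bits.
Fix one application of Theorem~\ref{thm:scale}.
The auction ends with $0 \leq p_1 \leq k = O(n)$.
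Every later change of $\phi$ has some size $D$, where $D = 1$ in Case~1 of
Lemma~\ref{lem:sweep} and $D$ is as in~\eqref{eq:update} otherwise.
Such a change increases $p_1$ by between $0$ and $D$ everywhere, by exactly $D$
on surplus elements, and by $0$ on deficit elements.
So the partial solution stays anchored.
An element that is a surplus element at the last change was one at all of these
changes, and by Lemma~\ref{lem:gap} their sizes sum to at most $7r$.
Thus $\max|w_1| \leq 2\max|w_1'| + O(n)$.
Over all $J$ bits this gives $\max|w_1| = O(n2^J) = O(nrW)$.
The same bound holds for $w_2 = c + \sigma - w_1$, and so all lengths and
distances are polynomial in $nW$.

Both algorithms do a polynomial amount of other work.
For the rank-query algorithm we can say more.
Each call to Lemma~\ref{lem:search} uses one of a constant number of sorted
lists: $S_2$ and $\overline{S_1}$ in the auction, and the open tails and the
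unmarked alive heads in Lemma~\ref{lem:both}.
After they are set up, these lists and the heaps of edges and labels undergo
$O(1)$ amortized updates per search or event.
Store the lists in balanced search trees and pass sets to the oracle as linked
lists, as in~\cite[Section~2]{tu2022}.
The overhead per query is then polylogarithmic, and the running time is
$\tO(n\sqrt{r}\log W \cdot \trank)$.
For the independence-query algorithm, we claim only the query bound and
polynomial time.

\section{Concluding Remarks}

For polynomially bounded weights, the known query bounds for weighted and
unweighted matroid intersection now agree up to logarithmic factors under both
oracles.
Lowering either exponent in Theorem~\ref{thm:result} would therefore also be
progress on the unweighted problem.
Under independence queries, our bottleneck is the $\tO(n\sqrt{r})$ cost of
Lemma~\ref{lem:dijkstra}, and a polynomial saving there would give an exponent
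below $3/4$.
The question from~\cite{tu2022} of a subquadratic bound that does not depend on
$W$ remains open, since Corollary~\ref{cor:strong} reaches only $\tO(nr)$ rank
queries.

\appendix

\section{Omitted Proofs}\label{app:proofs}

The three lemmas below are variants of known facts.
We prove them in the exact forms used above.

\begin{proof}[Proof of Lemma~\ref{lem:pivot}]
  Let $T' = T - b + a$.
  If $x = b$ or $y = a$, then $(x,y)$ is not an exchange pair of $T'$.
  It is thus a tight pair of $T$, as is $(b,a)$, and both conclusions follow.
  If $x = a$ or $y = b$, then $(x,y)$ must be a tight pair of $T'$.
  The conclusions are trivial for the pair $(a,b)$.
  For the other such pairs they follow from $f(a) = f(b)$ and the identities
  $T' - a + y = T - b + y$ and $T' - x + b = T - x + a$.

  In the remaining case, $x \in T \cap T'$, $y \notin T \cup T'$, $f(x) = f(y)$,
  and $(x,y)$ is an exchange pair of exactly one of the two bases.
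  If $(x,a)$ were not an exchange pair of $T$, then $a \in \spn(T - x)$.
  The independent sets $T - x$ and $T' - x$ have the same size and would then
  have the same span.
  If $(b,y)$ were not an exchange pair of $T$, then the circuit in $T + y$ would
  avoid $b$ and would also be the circuit in $T' + y$.
  In either situation,~\ref{f:circuit} would make $(x,y)$ an exchange pair of
  both bases or of neither.
  So $(x,a)$ and $(b,y)$ are both exchange pairs of $T$, and~\ref{f:local} gives
  \[
    f(x) \geq f(a) = f(b) \geq f(y) = f(x).
  \]
  Hence both are tight.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
  The basis $S'$ is $w_1^0$-maximum and $S_1$ is $w_1$-maximum, so
  \[
    p_1(S_1) = w_1^0(S_1) - w_1(S_1) \leq w_1^0(S') - w_1(S') = p_1(S').
  \]
  The function $w_2^0 - 2w_2' = (c - 2c') - 2(w_1' + w_2' - c')$ takes values in
  $[-4,1]$, and $S'$ is $w_2'$-maximum.
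  Hence $w_2^0(S_2) \leq w_2^0(S') + 5r$.
  As $S_2$ is $w_2$-maximum,
  \[
    p_2(S') = w_2(S') - w_2^0(S') \leq w_2(S_2) - w_2^0(S_2) + 5r
      = p_2(S_2) + 5r.
  \]
  The bounds on the slack say that $p_1 \leq p_2 \leq p_1 + 2$.
  Therefore
  \[
    p_1(S_1) \leq p_1(S') \leq p_2(S') \leq p_2(S_2) + 5r \leq p_1(S_2) + 7r.
  \]
  Subtract $p_1(S_1 \cap S_2)$ from both ends and use
  $p_1(S_2 \setminus S_1) = 0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
  Let $F$ be the set of vertices reachable from the sources in $G$, and suppose
  that it contains no sink.
  Because of the twin edges, $F$ is a union of twin pairs.
  Each of these pairs has a member in $T$, and a pair of sources has two, so
  $|T \cap F| > |F|/2$.
  No exchange edge leaves $F$.
  By~\ref{f:local}, applied to the function that is $-1$ on $F$ and $0$
  elsewhere, every basis of $\mathcal{N}$ has at least $|T \cap F|$ elements in
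  $F$.
  But $Z$ is a common basis, so $Z^1 \cup (\overline{Z})^2$ is a basis of
  $\mathcal{N}$ with exactly $|F|/2$ elements in $F$.
  This is a contradiction.
\end{proof}

\end{document}
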